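\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{An Infinite Series of Irregular Surfaces in $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

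Smooth irregular surfaces in complex $\PP^4$ are scarce. The published
examples known to us are the quintic elliptic scrolls, the elliptic conic
bundles of \cite{ADS}, abelian and bielliptic surfaces of degrees $10$ and
$15$ \cite{HM,Se,ADHPR1,ADHPR2}, the elliptic surfaces of degree $12$ of
\cite{AR}, and the pullbacks of all these by finite maps $\PP^4\to\PP^4$
(compare the list in \cite{AR}). Smoothing a union of two elliptic scrolls
gives nothing in $\PP^4$, and Ciliberto and Hulek \cite{CH1} showed that the
same happens in every projective space of even dimension. The purpose of this
paper is to show that no finite list is complete, even up to pullback. For
every $r\ge1$ we construct a family, with three moduli, of smooth surfaces in
$\PP^4$ with
$$
d=5\binom{r+2}{2},\qquad \pi=1+20\binom{r+2}{3},\qquad
\chi=50\binom{r+2}{4},\qquad q=2
$$
and fundamental group $\ZZ^4$ (Theorem \ref{surfaces}). They are of general
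type for $r\ge2$, and for infinitely many $r$, beginning with $r=2$ and
$d=30$, they are not pullbacks of any other surface. The construction also
yields infinitely many families of smooth irregular $n$-folds in $\PP^{2n}$
for each $n\ge2$ (Theorem \ref{existence}). In a smaller projective space
there are none, by \cite{Ba}. A variant of the argument shows that smooth
abelian surface scrolls of dimension $n$ exist in $\PP^{2n}$ for all $n$,
which answers a question of Ciliberto and Hulek \cite{CH3}
(Theorem \ref{scrolls}).

\section{Theta functions as tensors}\label{sec:theta}

We work over $\CC$. We write $\PP(V)$ for the space of lines in $V$ and put
$\ee(z)=e^{2\pi iz}$. Fix integers $n\ge2$ and $r\ge1$, and let
$$
a_0=2n+1,\qquad a_1=r,\qquad a_2=r+n+1 .
$$
Until the end of Section \ref{sec:surfaces} we assume that
\begin{equation}\label{coprime}
\text{two of the three numbers } a_0,\ a_1,\ a_2 \text{ are coprime.}
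\end{equation}
For $n=2$ this is no restriction, because $5$ cannot divide both $r$ and
$r+3$. For any $n$ it holds for infinitely many $r$. Choose an ordering
$(a,b,c)$ of $(a_0,a_1,a_2)$ with $\gcd(a,b)=1$.

To a point
$\Omega=\left(\begin{smallmatrix}\tau&\varepsilon\\
\varepsilon&\sigma\end{smallmatrix}\right)$
of the Siegel space $\HH_2$ we attach the abelian surface $B=\CC^2/\Lambda$,
where $\Lambda$ has the basis
$$
e_1=(1,0),\qquad e_2=(0,1),\qquad f_1=ab\,(\tau,\varepsilon),\qquad
f_2=c\,(\varepsilon,\sigma).
$$
Let $\alpha,\beta,\gamma$ be complex valued functions on $\ZZ/a$, $\ZZ/b$,
$\ZZ/c$ respectively, and consider the series
\begin{equation}\label{Phi}
\Phi(x,y;\alpha,\beta,\gamma)=\sum_{k,l\in\ZZ}\alpha_k\beta_k\gamma_l\,
\ee\left(\tfrac12\tau k^2+\varepsilon kl+\tfrac12\sigma l^2+kx+ly\right).
\end{equation}
As a function of $(x,y)$ it is periodic under $e_1$ and $e_2$. Translation by
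$f_1$, resp.\ $f_2$, multiplies it by $\ee(-\frac12\tau a^2b^2-abx)$, resp.\
$\ee(-\frac12\sigma c^2-cy)$. Hence it is a section of an ample line bundle
$L$ on $B$. Up to an overall sign, the Riemann form $E$ of $L$ is given by
$$
E(e_1,f_1)=ab,\qquad E(e_2,f_2)=c,
$$
the other pairs of basis vectors being orthogonal. In particular $h^0(L)=abc$
and $L^2=2abc$. Let $V_i$ be the space of functions on $\ZZ/a_i$. Since
$\ZZ/ab=\ZZ/a\times\ZZ/b$, uniqueness of Fourier coefficients shows that
$\Phi$ is an isomorphism
\begin{equation}\label{tensor}
V_0\otimes V_1\otimes V_2\;\cong\;H^0(B,L).
\end{equation}

Next consider the three lattices
$$
\Lambda+\ZZ\frac{e_1}{a}+\ZZ\frac{f_1}{a},\qquad
\Lambda+\ZZ\frac{e_1}{b}+\ZZ\frac{f_1}{b},\qquad
\Lambda+\ZZ\frac{e_2}{c}+\ZZ\frac{f_2}{c}.
$$
We denote the one which belongs to $a_i$ by $\Lambda_i$ and put
$T_i=\Lambda_i/\Lambda\cong(\ZZ/a_i)^2$. The sum of the subgroups
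$T_i\subset B$ is direct. Translating \eqref{Phi} by $e_1/a$ replaces
$\alpha_k$ by $\ee(k/a)\alpha_k$. Translating by $f_1/a$ replaces $\alpha_k$
by $\alpha_{k-b}$, up to the factor $\ee(-\frac12\tau b^2-bx)$. In both cases
$\beta$ and $\gamma$ are unchanged. The second lattice acts on $\beta$ in the
same way, and the third acts on $\gamma$ through
$\gamma_l\mapsto\ee(l/c)\gamma_l$ and $\gamma_l\mapsto\gamma_{l-1}$. The theta
group of $L$ acts faithfully on $H^0(L)$, so these operators generate three
commuting finite subgroups $G_i$ of the theta group, with
$$
1\to\mu_{a_i}\to G_i\to T_i\to0 .
$$
The group $G_i$ acts on \eqref{tensor} through the factor $V_i$ alone.

We set
$$
G=G_1\times G_2,\qquad T=T_1\times T_2,\qquad A=B/T,
$$
and we consider the $G$-equivariant bundles
$$
\cP=V_1\otimes\cO_B,\qquad \cQ=V_2^\vee\otimes L
$$
of ranks $a_1$ and $a_2$. As $G$ does not move the factor $V_0$, every
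$s\in V_0$ gives, by \eqref{tensor}, a $G$-equivariant map
$$
\varphi_s:\cP\to\cQ,
$$
and $\varphi_s\neq0$ if $s\neq 0$. Let
$$
\tilde X=\{(z,[s],[v]);\ \varphi_s(z)\,v=0\}\subset
W=B\times\PP(V_0)\times\PP(V_1).
$$
As a scheme, $\tilde X$ is cut out by $a_2$ sections of the ample line bundle
$L\boxtimes\cO(1)\boxtimes\cO(1)$. Its expected dimension is therefore
$2+2n+(r-1)-a_2=n$. The group $T$ acts freely on $W$, preserves $\tilde X$ and
acts trivially on $\PP(V_0)$. The object of our study is the quotient
$X=\tilde X/T$, together with the two projections
$$
\iota:X\to\PP(V_0)=\PP^{2n},\qquad p:X\to A .
$$
We have to prove that $\iota$ is an embedding and that $X$ is smooth. The two
questions are independent of each other.

\section{Embedding for Picard number one}\label{sec:embedding}

In this section $B$ has Picard number one. The first Chern class of a sheaf is
then a rational multiple of $L$, and we use this to compare such classes.
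Semistability means slope semistability with respect to $L$.

As in Reider's method \cite{R}, the tool is Bogomolov's inequality
\cite[Theorem 3.4.1]{HL}: a semistable torsion free sheaf $\cF$ on a smooth
projective surface satisfies
$$
\Delta(\cF)=c_1(\cF)^2-2\rk(\cF)\ch_2(\cF)\ge0 .
$$
We shall apply it to the cokernel of $\varphi_s$. One can regard $\cP$ and
$\cQ$ as semihomogeneous bundles on $A$ in the sense of Mukai \cite{Mu},
possibly twisted by a Brauer class. Presentations of stable sheaves by two
such bundles are studied in \cite{YY}, and the proof of Lemma \ref{stable}
follows a pattern familiar from \cite{Y}. The idea of mapping a surface to the
projective space of sections of a stable bundle, which is what $\iota$ does
for $r=1$, appears in Moretti's work on degrees of irrationality \cite{Mo}.

An element $(\zeta_1,\zeta_2)$ of $\mu_{a_1}\times\mu_{a_2}\subset G$ acts on
both $\cP$ and $\cQ$ as multiplication by $\zeta_1$. This restricts the
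invariant subsheaves severely.

\begin{lemma}\label{lattice}
Let $\cN\subset\cQ$ be a non-zero $G$-invariant subsheaf. Then there are
integers $i\ge0$ and $j$ with
$$
\rk\cN=ia_1+ja_2,\qquad c_1(\cN)=ja_2L .
$$
In particular $c_1(\cN)\le0$ whenever $\rk\cN<a_2$.
\end{lemma}

\begin{proof}
Let $\rho=\rk\cN$ and $c_1(\cN)=mL$ with $m\in\QQ$. The line bundle $\det\cN$
is $G$-equivariant, and $(\zeta_1,\zeta_2)$ acts on it by $\zeta_1^\rho$. Let
$g,g'\in G$ lie over the translations by $\lambda,\lambda'$. With a fixed sign
convention, their commutator acts on $L$ by $\ee(E(\lambda,\lambda'))$ and on
$\det\cN$ by $\ee(mE(\lambda,\lambda'))$, see \cite[Section 6.3]{BL}. Taking
$g$ and $g'$ in $G_1$ or $G_2$ we find
\begin{equation}\label{three}
mE(\Lambda_1,\Lambda_2)\subset\ZZ,\qquad
mE(\Lambda_2,\Lambda_2)\subset\ZZ,\qquad
(m-\rho)E(\Lambda_1,\Lambda_1)\subset\ZZ .
\end{equation}
Now $E(e_1/a,f_1)=b$, $E(e_1/b,f_1)=a$ and $E(e_2/c,f_2)=1$. Two of these
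three numbers lie in $E(\Lambda_1,\Lambda_2)$, and any two of them are
coprime. So the first relation in \eqref{three} gives $m\in\ZZ$. Moreover
$E(\Lambda_i,\Lambda_i)$ contains a reduced fraction with denominator $a_i$,
namely $b/a$, $a/b$ or $1/c$. The other two relations thus give $m=ja_2$ and
$\rho-m=ia_1$ with $i,j\in\ZZ$.

Being a sum of copies of $L$, the bundle $\cQ$ is semistable. Hence
$m\le\rho$, that is $i\ge0$. Finally, if $j\ge1$ then $\rho\ge a_2$.
\end{proof}

\begin{lemma}\label{stable}
For every $s\ne0$ the map $\varphi_s$ is injective, and its cokernel $\cF_s$
is torsion free and semistable of rank $n+1$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lattice} to the image of $\varphi_s$. This sheaf is globally
generated, so $j\ge0$. Its rank is positive and at most $a_1<a_2$, which
leaves only $(i,j)=(1,0)$. Thus $\varphi_s$ is injective, and we view $\cP$ as
a subsheaf of $\cQ$.

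The saturation $\cN$ of $\cP$ is invariant of rank $a_1$, hence
$c_1(\cN)\le0=c_1(\cP)$. So $\cN/\cP$ has finite support. Since $\cP$ is
locally free and $\cN$ is torsion free, $\cN=\cP$. This proves that $\cF_s$ is
torsion free.

If $\cF_s$ were not semistable, its maximal destabilizing subsheaf would be
$G$-invariant, by uniqueness. It would have rank at most $n$ and, since
$c_1(\cF_s)=a_2L$, positive first Chern class. Its preimage in $\cQ$ would
contradict Lemma \ref{lattice}.
\end{proof}

\begin{theorem}[Embedding]\label{embedding}
If $B$ has Picard number one, then $\iota:X\to\PP^{2n}$ is a closed embedding.
\end{theorem}

\begin{proof}
Fix $s\neq0$ and write $\cF=\cF_s$. From $L^2=2a_0a_1a_2$ and
$|T|=a_1^2a_2^2$ we get
$$
\Delta(\cF)=a_2^2L^2-(a_2-a_1)a_2L^2=a_1a_2L^2=2(2n+1)|T| .
$$
The sheaf $\cF^{\vee\vee}/\cF$ is $G$-equivariant and $T$ acts freely on $B$.
Its length is therefore $\ell|T|$ for an integer $\ell\ge0$. The bundle
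$\cF^{\vee\vee}$ is semistable by Lemma \ref{stable}, so that
\begin{equation}\label{bogomolov}
0\le\Delta(\cF^{\vee\vee})=2\bigl(2n+1-(n+1)\ell\bigr)|T| .
\end{equation}
It follows that $\ell\le1$. Hence $\cF^{\vee\vee}/\cF\cong\cO_Z$, where $Z$ is
empty or a single reduced $T$-orbit. Consequently
$$
\coker\varphi_s^\vee\cong\mathcal{E}xt^1(\cF,\cO_B)\cong
\mathcal{E}xt^2(\cO_Z,\cO_B)\cong\cO_Z .
$$
The scheme theoretic fibre of $\tilde X\to\PP(V_0)$ over $[s]$ is
$\operatorname{Proj}\operatorname{Sym}(\coker\varphi_s^\vee)\cong Z$. Dividing
by $T$ we see that each fibre of $\iota$ is empty or one reduced point. Then
the proper map $\iota$ is finite, and $\cO_{\PP^{2n}}\to\iota_*\cO_X$ is
surjective by Nakayama's lemma.
\end{proof}

\section{Smoothness for general periods}\label{sec:smooth}

Once $\Omega$ is chosen, the equations of $\tilde X$ contain no parameters, so
Bertini's theorem is of no help. Instead we let $\tau$ tend to $i\infty$ and
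look for critical points of $\Phi$ in the limit. This requires the following
elementary fact.

\begin{lemma}\label{comb}
Let $a,b\ge1$ be coprime. Let $(w_k)_{k\in\ZZ}$ be a non-zero sequence with
finite support whose sum over every residue class modulo $a$, and over every
residue class modulo $b$, is zero. Assume also that $\sum kw_k=0$. Then the
support of $w$ contains two integers whose difference is $ia+jb$ with
$i,j\ge1$.
\end{lemma}

\begin{proof}
The Laurent polynomial $w(z)=\sum w_kz^k$ vanishes at all $a$-th and all
$b$-th roots of unity, and to second order at $z=1$. As $a$ and $b$ are
coprime,
$$
R(z)=\frac{w(z)}{(1-z^a)(1-z^b)}=w(z)\sum_{i,j\ge0}z^{ia+jb}
$$
is again a Laurent polynomial. If $k_1$ is the top degree of $w$, then
$z^{k_1-a-b}$ occurs in $R$. By the right hand expression,
$k_1-a-b=k+ia+jb$ for some $k$ with $w_k\ne0$ and some $i,j\ge0$.
\end{proof}

By a \emph{critical point} of $\Phi$ we mean a point
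$(x,y;\alpha,\beta,\gamma)$, with $\alpha$, $\beta$ and $\gamma$ all non-zero,
at which the partial derivatives with respect to all these variables vanish.
Since $\Phi$ is linear in $\alpha$, it vanishes at such a point. Hence
critical points are preserved by translations in $\Lambda$ and by rescaling
$\alpha$, $\beta$, $\gamma$.

\begin{proposition}\label{critical}
Fix $\sigma$ in the upper half plane and an irrational real number
$\varepsilon$. If $\tau=it$ with $t$ real and sufficiently large, then $\Phi$
has no critical point.
\end{proposition}

\begin{proof}
The functions $\vartheta_\gamma(y)=\sum_l\gamma_l\,\ee(\frac12\sigma l^2+ly)$
are the sections of a line bundle $M$ of degree $c$ on the elliptic curve
$C=\CC/(\ZZ+\ZZ c\sigma)$. We can write
$$
\Phi=\sum_{k\in\ZZ}u_k\,\vartheta_\gamma(y+k\varepsilon),\qquad
u_k=\alpha_k\beta_k\,\ee(\tfrac12\tau k^2+kx).
$$
The $u_k$ are not all zero, because $a$ and $b$ are coprime. The periodicity
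of $\alpha$ and $\beta$ gives, for all integers $k,i,j$,
\begin{equation}\label{exchange}
u_k\,u_{k+ia+jb}=\ee(ijab\,\tau)\,u_{k+ia}\,u_{k+jb}.
\end{equation}

Suppose that there is a critical point for each $t$ in a sequence tending to
infinity. After translating by multiples of $f_2$, $f_1$ and $e_2$, in this
order, we may assume that $y$ stays in a compact set and that
$\xi=-(\operatorname{Im}x)/t$ lies in $[0,ab)$. After rescaling we may assume
$\max_l|\gamma_l|=1$ and $\max_k|u_k|=1$. On each residue class modulo $ab$,
the number $|u_k|$ is a constant multiple of $\exp(-\pi t(k-\xi)^2)$.
Comparing $k$ with its representative in $[0,ab)$ we obtain
\begin{equation}\label{decay}
|u_k|\le\exp\bigl(-\pi t\,((k-\xi)^2-a^2b^2)\bigr).
\end{equation}
Pass to a subsequence along which $y$, $\gamma$ and all $u_k$ converge. From
now on these letters denote the limits, and $\vartheta=\vartheta_\gamma\ne0$.
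By \eqref{decay} the set $S=\{k;\ u_k\neq0\}$ is finite and non-empty. For
$i,j\ge1$ the right hand side of \eqref{exchange} tends to zero. Therefore
\begin{equation}\label{gaps}
\text{no two elements of $S$ differ by $ia+jb$ with $i,j\ge1$.}
\end{equation}

Since $\varepsilon$ is real, theta functions and their derivatives are
uniformly bounded at the points $y+k\varepsilon$. Together with \eqref{decay}
this allows us to pass to the limit in the equations of a critical point. Put
$w_k=u_k\vartheta(y+k\varepsilon)$. The equations
$\alpha_j\,\partial\Phi/\partial\alpha_j=0$,
$\beta_j\,\partial\Phi/\partial\beta_j=0$ and $\partial\Phi/\partial x=0$
become
\begin{equation}\label{eqw}
\sum_{k\equiv j\ (a)}w_k=0,\qquad \sum_{k\equiv j\ (b)}w_k=0
\quad\text{for all }j,\qquad \sum_kkw_k=0 .
\end{equation}
The derivatives with respect to $\gamma$ and $y$ give
\begin{align}
\sum_{k\in S}u_k\,\psi(y+k\varepsilon)&=0\quad\text{for all }
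\psi\in H^0(C,M),\label{eqgamma}\\
\sum_{k\in S}u_k\,\vartheta'(y+k\varepsilon)&=0.\label{eqy}
\end{align}

By \eqref{gaps}, \eqref{eqw} and Lemma \ref{comb}, all $w_k$ are zero. Thus
$\vartheta$ vanishes at the points $y+k\varepsilon$, $k\in S$. These are
distinct on $C$ because $\varepsilon$ is irrational, and so $|S|\le c$. On the
other hand, any $c-1$ points of $C$ impose independent conditions on $H^0(M)$.
Hence \eqref{eqgamma} forces $|S|=c$, and it determines $(u_k)$ up to a common
factor. The points $y+k\varepsilon$ are then all the zeros of $\vartheta$, and
these zeros are simple. The residue theorem for the elliptic function
$\psi/\vartheta$ reads
$$
\sum_{k\in S}\frac{\psi(y+k\varepsilon)}{\vartheta'(y+k\varepsilon)}=0 .
$$
It follows that $u_k=\kappa/\vartheta'(y+k\varepsilon)$ for a constant
$\kappa\neq0$. Now \eqref{eqy} says $c\kappa=0$, which is absurd.
\end{proof}

\begin{theorem}[Smoothness]\label{smooth}
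For $\Omega$ outside a proper closed analytic subset of $\HH_2$, the $a_2$
equations of $\tilde X$ have independent differentials at every point of
$\tilde X$. In particular $\tilde X$ and $X$ are smooth of dimension $n$.
\end{theorem}

\begin{proof}
The critical points form a closed analytic subset in the family of the
varieties $B\times\PP(V_0)\times\PP(V_1)\times\PP(V_2)$, which is proper over
$\HH_2$. Its image is analytic, and by Proposition \ref{critical} it is not
all of $\HH_2$.

Write $\Phi$ as a function of $z\in\CC^2$ and
$(s,v,w)\in V_0\times V_1\times V_2$. The equations of $\tilde X$ are
$\Phi(z;s,v,w)=0$ for $w\in V_2$, that is $\partial\Phi/\partial w=0$. A
linear relation among their differentials at a point of $\tilde X$ is a vector
$w\ne0$ for which the derivatives in $z$, $s$ and $v$ vanish as well. This is
a critical point. Finally, $\tilde X$ is not empty, since it is an
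intersection of $a_2<\dim W$ ample divisors.
\end{proof}

\section{Irregular varieties in $\PP^{2n}$}\label{sec:surfaces}

We can now combine the two preceding sections.

\begin{theorem}[Existence]\label{existence}
Let $n\ge2$ and $r\ge1$ satisfy \eqref{coprime}. For all $\Omega$ in a dense
open subset of $\HH_2$, the map $\iota$ embeds $X$ as a smooth connected
$n$-fold of degree
$$
(2n+1)\binom{r+n}{n}
$$
in $\PP^{2n}$. The map $p:X\to A$ is surjective and induces an isomorphism of
fundamental groups. In particular $\pi_1(X)\cong\ZZ^4$, $q(X)=2$, and $p$ is
the Albanese map.
\end{theorem}

\begin{proof}
Over the open set given by Theorem \ref{smooth}, the varieties $X$ form a
smooth proper family. In such a family it is an open condition that $\iota$ be
an embedding. By Theorem \ref{embedding} this condition holds whenever $B$ has
Picard number one, and these periods are dense.

Choose a general basis of $V_2$ and impose the corresponding equations of
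$\tilde X$ one at a time. The partial intersections are smooth along
$\tilde X$ by Theorem \ref{smooth}, and smooth elsewhere by Bertini's theorem.
Each is an ample divisor in the previous one. Since $n\ge2$, the Lefschetz
theorem shows that $\tilde X$ is connected and that
$\pi_1(\tilde X)\cong\pi_1(W)\cong\pi_1(B)$. As $T$ acts freely on $\tilde X$
and on $B$, we get $\pi_1(X)\cong\pi_1(A)$.

A fibre of $p$ is given by $r+n+1$ equations of bidegree $(1,1)$ in
$\PP^{2n}\times\PP^{r-1}$. It is not empty, because $r+n+1\le 2n+r-1$.

Let $H$ and $\zeta$ be the hyperplane classes of $\PP(V_0)$ and $\PP(V_1)$,
and put $D=H+\zeta+L$. The degree of $X$ is
$$
\frac{H^nD^{a_2}}{|T|}=\frac{(r+n+1)!}{2!\,n!\,(r-1)!}\cdot
\frac{2(2n+1)}{r(r+n+1)}=(2n+1)\binom{r+n}{n}. \qedhere
$$
\end{proof}

The Albanese surface $A$ is isogenous to $B$, so each of these families has
three moduli. We now specialize to $n=2$, where \eqref{coprime} is automatic.

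\begin{theorem}[Surfaces in $\PP^4$]\label{surfaces}
For every $r\ge1$ there is a family, with three moduli, of smooth surfaces
$X\subset\PP^4$ with $\pi_1(X)\cong\ZZ^4$ and the following properties.
\begin{enumerate}
\item[\rm(i)] The degree, the sectional genus and the other invariants are
$$
d=5\binom{r+2}{2},\quad \pi=1+20\binom{r+2}{3},\quad
\chi(\cO_X)=50\binom{r+2}{4},\quad K_X^2=\frac{5r(15r-19)}{12}\,d .
$$
\item[\rm(ii)] The Albanese map is surjective of degree $\binom{r+3}{4}$. If
$3\nmid r$, its target is a general abelian surface with a polarization of
type $(1,5r(r+3))$.
\item[\rm(iii)] If $r\ge2$, then $X$ is of general type.
\end{enumerate}
\end{theorem}

\begin{proof}
We take the surfaces of Theorem \ref{existence}, choosing the ordering
$(a,b,c)=(r,r+3,5)$ when $3\nmid r$. Regard $H$, $\zeta$, $L$ as rational
classes on $X$ and put $N=d/12$. Expanding $D^{r+3}$ on $W$ and dividing by
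$|T|$, we obtain the following intersection numbers on $X$:
$$
\begin{array}{lll}
H^2=12N, & H\zeta=4(r-1)N, & HL=8N,\\[1mm]
\zeta^2=(r-1)(r-2)N,\quad & \zeta L=2(r-1)N,\quad & L^2=2N .
\end{array}
$$
The normal bundle of $\tilde X$ in $W$ is a sum of $r+3$ copies of $\cO(D)$.
Hence
$$
K_X=(r+3)D-5H-r\zeta,\qquad K_X^2-2c_2(X)=5H^2+r\zeta^2-(r+3)D^2 .
$$
This gives
$$
HK_X=(32r-12)N,\qquad K_X^2=5r(15r-19)N,\qquad c_2(X)=5r(9r-5)N,
$$
and (i) follows from adjunction and Noether's formula.

The degree of $p$ is that of the Segre variety $\PP^4\times\PP^{r-1}$, which
is $\binom{r+3}{4}$. If $3\nmid r$, the lattice of $A$ has the basis $e_1/ab$,
$f_1/ab$, $e_2$, $f_2$, and on it $ab\,E$ is a polarization of type $(1,5ab)$.
As $\Omega$ runs through $\HH_2$ we obtain every polarized surface of this
type. This proves (ii).

A surface which maps onto an abelian surface is not ruled. For $r\ge2$ we also
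have $K_X^2>0$, whence (iii).
\end{proof}

\begin{remark}
The series begins as follows.
$$
\begin{array}{c|rrrrc}
r & d & \pi & \chi & K^2 & \deg p\\ \hline
1 & 15 & 21 & 0 & -25 & 1\\
2 & 30 & 81 & 50 & 275 & 5\\
3 & 50 & 201 & 250 & 1625 & 15\\
4 & 75 & 401 & 750 & 5125 & 35
\end{array}
$$
For $r=1$ we get non-minimal abelian surfaces with the invariants of those in
\cite{ADHPR2}, and we do not claim that these are new. Setting $r=0$ in (i)
gives the invariants of the quintic elliptic scroll. The double point formula
$d^2-10d-5HK_X-2K_X^2+12\chi=0$ was not used above. It holds identically in
$r$, which is an independent check on Theorem \ref{embedding}.
\end{remark}

\begin{cor}\label{pullback}
For $r=2$ and for infinitely many other $r$, the surfaces $X$ are not
pullbacks of any surface by a finite map $\PP^4\to\PP^4$ of degree greater
than one. Hence the smooth irregular surfaces in $\PP^4$ cannot be obtained by
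pullback from finitely many families.
\end{cor}

\begin{proof}
Pulling back a surface by forms of degree $m$ multiplies its degree by $m^2$.
So it suffices that $d=5(r+1)(r+2)/2$ be square free, as it is for $r=2$. Let
$r=20k$ with $1\le k\le R$. Then $d$ is divisible neither by $4$ nor by $25$.
For any other prime $\ell$, the condition $\ell^2\mid d$ means $r\equiv-1$ or
$-2$ modulo $\ell^2$. This excludes at most $2R/\ell^2+2$ values of $k$, and
none if $\ell^2>20R+2$. The sum of $2/\ell^2$ over all odd primes is less than
$1/2$. Hence at least $R/2-O(\sqrt R)$ values of $k$ remain.
\end{proof}

\begin{cor}\label{hilbert}
If $r\ge2$ and $3\nmid r$, then the Hilbert scheme of smooth surfaces of
degree $5\binom{r+2}{2}$ in $\PP^4$ has a component which is not unirational.
\end{cor}

\begin{proof}
Put $t=5r(r+3)\ge50$. Let $\mathcal H$ be a component which contains the
surfaces $X$ for all $\Omega$ in some small ball. The hyperplane class
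polarizes the Picard varieties of the surfaces in $\mathcal H$, and the
associated primitive polarization has constant type. Looking at a member with
$A$ of Picard number one we see that this type is $(1,t)$. By
Theorem \ref{surfaces}\,(ii), the resulting map from $\mathcal H$ to the
moduli space of $(1,t)$-polarized abelian surfaces is dominant. Gritsenko
\cite{G} proved that this moduli space is not unirational if $t>36$.
\end{proof}

\begin{remark}
All our varieties have irregularity $2$. They give no information on Van de
Ven's question whether $q\le2$ for smooth surfaces in $\PP^4$, for which see
\cite{CH3,NR}.
\end{remark}

\section{Abelian scrolls}

The numerical coincidence behind \eqref{bogomolov} has a dual form. Let
$S\subset\PP^{2n}$ be an abelian surface embedded by a polarization $M$ of
type $(1,2n+1)$, and let $K(M)$ be the kernel of this polarization. A subgroup
$\Gamma\subset S$ of order $n-1$ defines the \emph{abelian scroll}
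$$
Y=\bigcup_{x\in S}\langle x+\Gamma\rangle\subset\PP^{2n},
$$
where the brackets denote the linear span. Smooth scrolls of this kind were
found for $n=3$ in \cite{CH2}. Their existence for larger $n$ is the question
left open in \cite{CH3}.

\begin{theorem}[Scrolls]\label{scrolls}
Let $n\ge3$. Assume that $S$ has Picard number one and that $\Gamma$ is cyclic
of order $n-1$ with $\Gamma\cap K(M)=0$. Then $Y$ is a smooth $n$-fold,
isomorphic to a $\PP^{n-2}$-bundle over $S/\Gamma$.
\end{theorem}

\begin{proof}
Let $f:S\to\bar S=S/\Gamma$ be the quotient map and $\cE=f_*M$. This is a
bundle of rank $n-1$ with $H^0(\cE)=H^0(M)$. The tautological linear system
maps $\operatorname{Proj}\operatorname{Sym}\cE$ onto $Y$, sending the fibre
over $f(x)$ to $\langle x+\Gamma\rangle$. To prove that this map is an
embedding, it suffices to show that $H^1(\cE')=0$ for every subsheaf
$\cE'\subset\cE$ of colength $\ell\le2$.

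A line bundle on $\bar S$ pulls back to a $\Gamma$-invariant line bundle of
class $mM$, $m\in\ZZ$. Invariance means $m\Gamma\subset K(M)$, so $n-1$
divides $m$. Now $f^*\cE$ is a sum of $n-1$ translates of $M$. It follows that
$h=c_1(\cE)$ generates the N\'eron--Severi group of $\bar S$, that
$h^2=2(n-1)(2n+1)$, and that $\cE$ is semistable. In particular every subsheaf
of $\cE$ of rank less than $n-1$ has $c_1\le0$.

Suppose $H^1(\cE')\ne0$. Serre duality gives a non-split extension
$$
0\to\cO_{\bar S}\to\cF\to\cE'\to0 .
$$
The sheaf $\cF$ is torsion free of rank $n$, with $c_1=h$ and
$\ch_2=2n+1-\ell$. Thus
$$
\Delta(\cF)=2\bigl(n\ell-(2n+1)\bigr)<0 .
$$
By Bogomolov's inequality, $\cF$ has a saturated subsheaf $\cN$ of rank less
than $n$ with $c_1(\cN)\ge h$. Since $c_1(\cN\cap\cO_{\bar S})\le0$, the image
of $\cN$ in $\cE'$ also has $c_1\ge h$, and so it has rank $n-1$. Hence
$\cN\cap\cO_{\bar S}=0$. Then $\cF/\cN$ is a torsion free sheaf of rank one
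with $c_1\le0$ which contains $\cO_{\bar S}$. It must be equal to
$\cO_{\bar S}$, so the extension splits. This contradiction proves the
theorem.
\end{proof}

\end{document}
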